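\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\bark}{\overline k}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{Ample bundles, Schottky and Torelli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\noindent 2020 MSC: 14H42 (primary), 14H40, 14J60, 14K05 (secondary)

\begin{abstract}
We classify, in characteristic zero, the ample vector bundles of rank
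$r\ge 2$ on an abelian variety of dimension $g\ge 2$ whose determinant
is as small as possible, namely a principal polarization. This gives a
new solution of the Schottky problem. There are three results.

\begin{enumerate}
\item\label{one} (Theorem \ref{main}.)
A principally polarized abelian variety (ppav) is the Jacobian of a
smooth curve $C$ if and only if its polarization is the determinant of
an ample vector bundle $E$ of some rank $r\ge 2$. Every such $E$ is a
Picard bundle; in particular $r\ge g$ and $\PP(E)$ is the symmetric
product $C^{(r+g-1)}$.

\item\label{two} (Theorem \ref{families}.)
Over any Noetherian base of characteristic zero, a principally polarized
abelian scheme that carries such a bundle is the Jacobian of a smooth
curve constructed from the bundle. No quadratic twist is needed.

\item\label{three} (Theorem \ref{twist}.)
On a non-hyperelliptic Jacobian the bundles in question of any given rank
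$r\ge g$ form two families. Serre's quadratic character describes how the
Galois group permutes them.
\end{enumerate}
\end{abstract}

\medskip
That Picard bundles are ample is classical \cite[VII.2]{ACGH}; the content
of (\ref{one}) is the converse. Kempf \cite{Ke} and Mukai \cite{M1} showed
that on a non-hyperelliptic Jacobian a small deformation of a Picard bundle
is another. The closest earlier result is due to L\'opez Mart\'in,
Mistretta and S\'anchez G\'omez \cite{LMS}. They characterize Jacobians by
the existence of a sheaf that has all the Chern classes of a Picard bundle
and whose Fourier--Mukai transform is concentrated in one degree. These
two hypotheses make the transform a sheaf on a curve of minimal class, to
which Matsusaka's criterion applies. Here both are deduced from
ampleness and the value of $c_1$. In contrast to the characterizations by
trisecants \cite{Kr} and by $\Gamma_{00}$ \cite{GS}, no relation between
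theta functions is assumed, and $E$ is not assumed to have any sections.

The proof has two steps. The higher Chern characters of $E$ define
operators on holomorphic forms. Their eigenvalues are algebraic integers,
and the Hodge--Riemann relations of Lu and Zheng \cite{LZ} confine all the
conjugates of these to the interval $(-1,1)$, so that they vanish. We then
convolve $E$ with the theta bundle and evaluate at a point. This device is
borrowed from Meng and Popa \cite{MP}, who apply it to ideal sheaves (see
also Huang and Jiang \cite{HJ}). They show that evaluation at certain
special points is zero. We show instead that evaluation at a general point
is surjective and has homogeneous kernel, and this produces the curve.

The twist in (\ref{two}) and (\ref{three}) was found by Serre \cite{LS}.
Fryers and Shepherd-Barron \cite{FSB} extended it to normal bases and
identified it with the Galois action on the two projections of
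$C\times C$, starting from a ppav already known to be geometrically a
Jacobian. In our approach one bundle certifies that the ppav is a Jacobian,
recovers the curve and fixes the sign.

Characteristic zero is needed throughout Section 1, and we do not know
whether (\ref{one}) holds in characteristic $p$.

\section{The Chern classes}

\emph{In this section and the next the ground field is $\C$.}

Fix a ppav $(A,\lambda)$ of dimension $g\ge 2$ and a symmetric theta divisor
$\Theta$. Put $M=\sO_A(\Theta)$, $\theta=c_1(M)$ and $\theta_k=\theta^k/k!$.
Chern classes are taken in singular cohomology. The \emph{degree} of a
coherent sheaf $F$ is $\deg F=c_1(F).\theta_{g-1}$, so that $\deg M=g$, and
semistability means slope semistability for this degree. Projective
bundles parametrize quotients.

Call a vector bundle $E$ on $A$ \emph{minimal} if it is ample, its rank
$r$ is at least $2$ and $c_1(E)=\theta$. We shall show in this section that a
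minimal bundle has the Chern character of a Picard bundle.

Let $0\le k\le g$. Multiplication by $\theta_k$ is an isomorphism
$H^{g-k,0}(A)\to H^{g,k}(A)$. So a class $\xi\in H^{k,k}(A)$ defines an
endomorphism $u_\xi$ of $H^{g-k,0}(A)$ by
$$\xi\wedge\eta=\theta_k\wedge u_\xi(\eta).$$
If $\xi$ is real, then $u_\xi$ is self-adjoint for the positive definite
Hermitian form $i^{(g-k)^2}\int_A\theta_k\wedge\eta\wedge\overline{\eta'}$.

\begin{lemma}\label{operator}
\textup{(i)} If $u_\xi=0$ then $\xi=0$.

\textup{(ii)} If $\xi$ is an integral class, then the eigenvalues of
$u_\xi$ are algebraic integers.

\textup{(iii)} Suppose that $E$ is a vector bundle on $A$, that
$\sigma\in\Aut(\C)$ and that $a$ is an eigenvalue of $u_{\ch_k(E)}$. Then
$\sigma(a)$ is an eigenvalue of $u_{\ch_k(E^\sigma)}$, where $E^\sigma$ is the
conjugate bundle on the conjugate ppav $(A^\sigma,\lambda^\sigma)$.
\end{lemma}

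\begin{proof}
Put $V=H^{1,0}(A)$. Then $H^{k,k}(A)=\bigwedge^kV\otimes\bigwedge^k\overline V$
and the pairing $\bigwedge^kV\times\bigwedge^{g-k}V\to\bigwedge^gV$ is perfect.
This gives (i).

Choose a basis $a_1,b_1,\ldots,a_g,b_g$ of $H^1(A,\Z)$ with
$\theta=\sum a_j\wedge b_j$. Let $L$ be multiplication by $\theta$ and
$\Lambda$ the lowering operator of the corresponding $\mathfrak{sl}_2$.
Then $\Lambda=\sum\Lambda_j$, where $\Lambda_j$ is the contraction that
removes $a_j\wedge b_j$. The $\Lambda_j$ are integral, commute and have
square zero, so that $\Lambda^k/k!$ preserves $H^*(A,\Z)$. A class
$\eta\in H^{g-k,0}(A)$ is primitive, and so $\Lambda^kL^k\eta=(k!)^2\eta$.
Therefore $u_\xi$ is the restriction to $H^{g-k,0}(A)$ of the operator
$$\eta\mapsto\frac{\Lambda^k}{k!}(\xi\wedge\eta)$$
on $H^{g-k}(A,\C)$. When $\xi$ is integral this operator preserves
$H^{g-k}(A,\Z)$, which gives (ii).

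Regarded as elements of $H^k(A,\Omega^k_A)$, the classes $\ch_k(E)$ and
$\theta_k=\ch_k(M)$ are defined algebraically, as traces of powers of
Atiyah classes, up to one and the same non-zero constant. This constant
cancels in the definition of $u_{\ch_k(E)}$. So the construction of this
endomorphism of $H^0(A,\Omega_A^{g-k})$ commutes with base change by
$\sigma$, and (iii) follows.
\end{proof}

For a partition $\mu$ of $k$, let $s_\mu(E)=\det(c_{\mu_i+j-i}(E))$ be the
Schur class of $E$. We need the following case of the Hodge--Riemann
relations of Lu and Zheng \cite[Theorem 1.1]{LZ}: if $E$ is an ample bundle
of rank at least $\mu_1$ on a smooth projective variety $X$ of dimension
$g$, then the Hermitian form
$$i^{(g-k)^2}\int_X s_\mu(E)\wedge\eta\wedge\overline{\eta'}$$
is positive definite on $H^{g-k,0}(X)$. (Their theorem concerns the
primitive part of $H^{p,q}(X)$ when $H^{p-2,q-2}(X)=0$. For $q=0$ this
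hypothesis is vacuous and every class is primitive.) On $A$ this says that
the eigenvalues of $u_{s_\mu(E)}$ are positive.

\begin{proposition}\label{chern}
If $E$ is minimal of rank $r$, then $\ch(E)=r+\theta$.
\end{proposition}

\begin{proof}
We prove by induction on $k$, for $2\le k\le g$ and for all minimal
bundles on all $g$-dimensional ppav's at once, that $\ch_k=0$.

Let $h_j$ be the $j$th complete symmetric function of the Chern roots of
$E$, so that
$$\sum_{j\ge 0}h_j=\exp\Big(\sum_{j\ge1}(j-1)!\,\ch_j(E)\Big).$$
By the induction hypothesis $\ch_j(E)=0$ for $2\le j<k$. Hence
$h_{k-1}=\theta_{k-1}$ and
\begin{align*}
s_{(1^k)}(E)&=h_k=\theta_k+(k-1)!\,\ch_k(E),\\
s_{(2,1^{k-2})}(E)&=h_{k-1}h_1-h_k=(k-1)\theta_k-(k-1)!\,\ch_k(E).
\end{align*}
Since $r\ge 2$, the theorem of Lu and Zheng applies to both classes. So
every eigenvalue $a$ of $u=u_{\ch_k(E)}$ satisfies
$$-1\le-\frac1{(k-1)!}<a<\frac1{(k-2)!}\le 1.$$

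Each conjugate $E^\sigma$ is also minimal, so that $|\sigma(a)|<1$ for every
$\sigma\in\Aut(\C)$, by Lemma \ref{operator}(iii). The Chern character of a
bundle on a torus is integral, by the K\"unneth formula in topological
$K$-theory, and so $a$ is an algebraic integer. Its norm is then a rational
integer of absolute value less than $1$, so $a=0$. Since $u$ is
self-adjoint it vanishes, and $\ch_k(E)=0$ by Lemma \ref{operator}(i).
\end{proof}

There are two further consequences of ampleness to record.

\begin{lemma}\label{positivity}
Suppose that $E$ is minimal of rank $r$.

\textup{(i)} Every subsheaf of $E$ of rank less than $r$ has degree at
most $0$.

\textup{(ii)} $H^i(A,E\otimes M\otimes P)=0$ for all $i>0$ and all
$P\in\Pic^0_A$.
\end{lemma}

\begin{proof}
For (i) we may assume that the subsheaf is saturated. Let $Q$ be the
quotient, of rank $q>0$, and put $D=c_1(Q)$. The line bundle $\det Q$
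receives a non-zero map from the ample bundle $\bigwedge^qE$, so is big.
A big line bundle on an abelian variety is ample, so $D^g\ge g!$, by
Riemann--Roch. The Hodge-type inequality
$$D.\theta^{g-1}\ge (D^g)^{1/g}(\theta^g)^{(g-1)/g}\ge g!$$
now shows that $\deg Q\ge g=\deg E$.

Since $K_A$ is trivial and $M\otimes P$ is numerically equivalent to
$\det E$, (ii) is Griffiths' vanishing theorem \cite[7.3.A]{La}.
\end{proof}

\section{Convolution and the curve}

We begin by recalling what we need about the Fourier--Mukai transform
\cite{M1}, \cite{M2}.

Identify $A$ with its dual by $\lambda$, let $P_c$ be the line bundle
corresponding to $c\in A$ and let $\Phi$ be the Fourier--Mukai
autoequivalence of $D^b(A)$. Then $\Phi\circ\Phi\cong[-1_A]^*[-g]$, the
transform of the skyscraper sheaf $\C(c)$ is $P_c$, that of $P_c$ is
supported at one point, and $\Phi(M)$ is a line bundle of class $-\theta$.
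Translations are exchanged with twists by elements of $\Pic^0_A$.
On Chern characters $\Phi$ acts by
$\theta_k\mapsto(-1)^{g-k}\theta_{g-k}$. If $m:A\times A\to A$ is the
addition and $F*G=Rm_*(F\boxtimes G)$, then there is a functorial
isomorphism
$$\Phi(F*G)\cong\Phi(F)\otimes^L\Phi(G).$$

Suppose that $A$ is the Jacobian of a smooth curve $C$, embedded in $A$ by an
Abel--Jacobi map, possibly followed by $[-1_A]$ and a translation. A
\emph{Picard bundle} is a bundle $E=\Phi(N)[1]$, where $N$ is a line bundle
on $C$ of negative degree. If $\deg N=g-1-r$, so that $r\ge g$, then
$\ch(E)=r+\theta$ and $\PP(E)=C^{(r+g-1)}$. Moreover, $E$ is ample
\cite[VII.2]{ACGH}, and so minimal.

The next result is the main step. It holds for any ppav.

\begin{proposition}\label{curve}
Suppose that $E$ is a vector bundle on $A$ such that
\begin{enumerate}
\item[\textup{(a)}] $\ch(E)=r+\theta$;
\item[\textup{(b)}] every subsheaf of $E$ of rank less than $r$ has degree
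at most $0$;
\item[\textup{(c)}] $H^i(A,E\otimes M\otimes P)=0$ for all $i>0$ and all
$P\in\Pic^0_A$.
\end{enumerate}
Then $r\ge g$ and $E\cong\Phi(N)[1]$, where $N$ is a sheaf of pure dimension
$1$ with $\ch(N)=\theta_{g-1}-r\theta_g$.
\end{proposition}

\begin{proof}
By (a), the total Chern class of $E$ is $e^\theta$. So $c_g(E)\ne0$, and
$r\ge g$.

Put $E'=E*M$. By (c), this is a vector bundle. Its fibre at $y\in A$ is
the space of global sections of the bundle on $A$ whose fibre at $x$ is
$E(y-x)\otimes M(x)$. Since
$$\ch\Phi(E')=(-1)^{g-1}(\theta_{g-1}-r\theta_g)e^{-\theta}
=(-1)^{g-1}\big(\theta_{g-1}-(r+g)\theta_g\big),$$
we have
$$\ch(E')=r+g+\theta.$$

For $c\in A$, the restriction $M\to M\otimes\C(c)$ induces a map
$$\phi_c:E'\to E_c:=E*(M\otimes\C(c)).$$
Here $E_c$ is a translate of $E$, so satisfies (b), and on fibres $\phi_c$
is evaluation of sections at $x=c$. Let $K_c$, $I_c$ and $Q_c$ be the
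kernel, image and cokernel of $\phi_c$. The maps $\phi_c$ are the
restrictions of a single map of bundles on $A\times A$. So, by generic
flatness, there is a dense open subset $U$ of $A$ on which $\ch(Q_c)$ is
independent of $c$.

\begin{lemma}\label{key}
If $S$ is a subsheaf of $E'$ of positive degree, then $\phi_c(S)$ has rank
$r$ for some $c\in U$.
\end{lemma}

\begin{proof}
Use induction on the rank of $S$. At a general point $y$ the fibre of $S$
is a non-zero subspace of the fibre of $E'$. A non-zero section of a vector
bundle cannot vanish everywhere on $U$, so $\phi_c(S)\ne 0$ for some
$c\in U$. If $\phi_c(S)$ has rank $r$ we are done. If not, then its degree
is at most $0$, by (b). In that case $S\cap K_c$ has positive degree and
smaller rank than $S$, and the induction hypothesis applies to it.
\end{proof}

Taking $S=E'$ shows that $I_c$ has rank $r$ for one, and so for every,
$c\in U$. Thus $\delta=c_1(Q_c)$ is the class of an effective divisor,
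possibly zero, and does not depend on $c\in U$. Moreover
$$c_1(I_c)=\theta-\delta\quad\text{and}\quad\ch(K_c)=g+\ch(Q_c).$$
Fix $c\in U$.

\begin{lemma}\label{semistable}
$\delta=0$ and $K_c$ is semistable of degree $0$.
\end{lemma}

\begin{proof}
Suppose that $\delta\ne0$. Then $K_c$ has positive degree, so by Lemma
\ref{key} there is a point $c'\in U$ such that $\phi_{c'}(K_c)$ has rank
$r$. The sheaf $K_c$ is torsion-free of rank $g\le r$. So $g=r$ and
$\phi_{c'}$ embeds $K_c$ in $I_{c'}$ as a subsheaf of full rank. Therefore
$$c_1(I_{c'})-c_1(K_c)=\theta-2\delta$$
is effective. That is, some translate of $\Theta$ has the form $2D+D'$ with
$D>0$ and $D'\ge0$. This is impossible, since theta divisors are reduced.

So $\deg K_c=0$. By Lemma \ref{key} again, a subsheaf of $K_c$ of positive
degree would have rank at least $r$, and so would be of full rank in $K_c$.
But the degree of such a subsheaf is at most $\deg K_c$.
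\end{proof}

\begin{lemma}\label{flat}
$\phi_c$ is surjective and $K_c$ is an iterated extension of elements of
$\Pic^0_A$.
\end{lemma}

\begin{proof}
Since $\delta=0$, the support of $Q_c$ has codimension at least $2$. So
$\ch_2(K_c)=\ch_2(Q_c)$ is effective and $\ch_2(K_c).\theta^{g-2}\ge0$.
Bogomolov's inequality gives the opposite inequality, so
$\ch_2(K_c).\theta^{g-2}=0$. Also $K_c$ is reflexive, being the kernel of a
map of vector bundles.

Simpson proved \cite[Theorem 2]{Si} that a semistable reflexive sheaf with
$\ch_1.\theta^{g-1}=\ch_2.\theta^{g-2}=0$ is an iterated extension of stable
vector bundles with vanishing Chern classes. These come from irreducible
unitary representations of $\pi_1(A)$, by \cite{UY}, and so are elements of
$\Pic^0_A$. In particular $\ch(K_c)=g$. Then $\ch(Q_c)=0$, so that $Q_c=0$.
\end{proof}

Now apply $\Phi$ to the exact sequence $0\to K_c\to E'\to E_c\to0$. The
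transform of $M\to M\otimes\C(c)$ is a non-zero map $\Phi(M)\to P_c$ of line
bundles, whose zero locus is a translate $\Theta'$ of $\Theta$. The
transform of $\phi_c$ is the tensor product of this map with $\Phi(E)$. So
$$\Phi(E)\otimes^L(P_c\otimes\sO_{\Theta'})\cong\Phi(K_c)[1],$$
and the right hand side has finite support, by Lemma \ref{flat}. Hence
$\Supp\Phi(E)$ meets the ample divisor $\Theta'$ in a finite set, and so has
dimension at most $1$.

Locally $\Phi(E)$ is represented by a complex $F^0\to\cdots\to F^g$ of free
modules of finite rank. Its cohomology is supported in codimension at least
$g-1$, so vanishes in degrees less than $g-1$, by the acyclicity lemma of
Peskine and Szpiro. It vanishes in degree $g$ too. Indeed,
$H^g(A,E\otimes P)$ is dual to $\Hom(E,P^{-1})$, and the kernel of a
non-zero map $E\to P^{-1}$ would have rank $r-1$ and degree at least $g$,
contrary to (b).

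So $\Phi(E)\cong N'[1-g]$ for a sheaf $N'$ that locally has a free
resolution of length $g-1$. Then $N'$ has positive depth at each closed
point of its support, and so is pure of dimension $1$. By (a),
$\ch(N')=\theta_{g-1}-r\theta_g$. Taking $N=[-1_A]^*N'$ completes the proof
of Proposition \ref{curve}.
\end{proof}

We use Matsusaka's criterion in the following form (\cite{Ma}, \cite{Ho},
\cite{R}; see \cite[11.8.1]{BL}). Suppose that $\sum m_iC_i$ is an effective
$1$-cycle on $A$ of class $\theta_{g-1}$, with distinct components $C_i$.
Then each $m_i=1$, each $C_i$ is smooth and the inclusions $C_i\to A$ induce
an isomorphism $\prod JC_i\to A$ of ppav's.

\begin{theorem}\label{main}
\textup{(i)} A ppav of dimension at least $2$ is the Jacobian of a smooth
curve if and only if it carries an ample vector bundle $E$ of rank at least
$2$ with $c_1(E)=\theta$.

\textup{(ii)} Every such bundle is a Picard bundle.
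\end{theorem}

\begin{proof}
We have seen that Jacobians carry minimal bundles. Conversely, suppose that
$E$ is minimal of rank $r$. By Proposition \ref{chern} and Lemma
\ref{positivity}, the hypotheses of Proposition \ref{curve} hold. So
$r\ge g$ and $E=\Phi(N)[1]$, where $\chi(N)=-r$ and the support cycle of
$N$ has class $\theta_{g-1}$.

By Matsusaka's criterion, $A=J_1\times\cdots\times J_n$ with $J_i=JC_i$,
where $C_i$ is an Abel--Jacobi curve in a coset of $J_i$. Since $N$ is pure
and has multiplicity $1$ along each $C_i$, it is a torsion-free sheaf of
rank $1$ on the reduced curve $Z=\bigcup C_i$. If $n=1$, then $N$ is a line
bundle of degree $g-1-r<0$ on $C_1$ and the theorem is proved. So suppose
that $n\ge2$.

Let $N_i$ be the line bundle $(N\otimes\sO_{C_i})/\text{torsion}$ on $C_i$.
There is an exact sequence
$$0\to N\to\textstyle\bigoplus N_i\to T\to0,$$
where $T$ is supported on the singular points of $Z$. Suppose that such a
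point $p$ lies on $e_p$ components. These are parallel to different factors
of $A$, so the maximal ideal $\mathfrak m$ of $\sO_{Z,p}$ is the direct sum
of the maximal ideals $\mathfrak m_i$ of the branches. Therefore
$\mathfrak mN_p=\bigoplus\mathfrak m_iN_{i,p}$, and $T$ has length at most
$e_p-1$ at $p$.

Form the bipartite graph whose vertices are the components and the singular
points of $Z$ and whose edges record incidence. A circuit would give a
relation $\sum(x_i-y_i)=0$ in $A$, where $x_i\ne y_i$ are points of $C_i$
and no index $i$ is repeated. This is impossible, because $x_i-y_i$ is a
non-zero element of $J_i$. So the graph is a forest and
$\sum_p(e_p-1)\le n-1$. Since $n\le g\le r$,
$$\sum\chi(N_i)\le-r+n-1<0.$$

Choose $i$ with $\chi(N_i)<0$ and put $B=\prod_{j\ne i}J_j$. The functor
$R^1\Phi$ is right exact on sheaves of dimension at most $1$, and commutes
with base change, so $R^1\Phi(N_i)|_B$ is a quotient of $E|_B$. The
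restriction of the Poincar\'e bundle to $C_i\times B$ is the pullback of
some $P\in\Pic^0_B$, so that
$$R^1\Phi(N_i)|_B\cong H^1(C_i,N_i)\otimes P\ne0.$$
Since $\dim B>0$, this contradicts the ampleness of $E$.
\end{proof}

The theorem can be stated without choosing a polarization in advance.

\begin{corollary}
Suppose that $E$ is an ample bundle of rank at least $2$ on an abelian
variety of dimension $g\ge2$. Then either $E$ is a Picard bundle on a
Jacobian, and $c_1(E)^g=g!$, or $c_1(E)^g\ge 2\cdot g!$.
\end{corollary}

\begin{proof}
$c_1(E)^g/g!=\chi(\det E)$ is a positive integer, and equals $1$ exactly
when $\det E$ is a principal polarization.
\end{proof}

\begin{remark}
The second bound is attained in every dimension. Take a curve of genus
$g+1$ that is a double cover of an elliptic curve and restrict a Picard
bundle to the Prym variety, on which the induced polarization has type
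$(1,\ldots,1,2)$.
\end{remark}

\begin{remark}
Ampleness cannot be weakened to nefness. On any ppav, $g+1$ general
translates of $\Theta$ have empty intersection. They embed $M^{-1}$ as a
sub-bundle of a sum of $g+1$ elements of $\Pic^0_A$, and the quotient is a
nef bundle of rank $g$ with $c_1=\theta$.
\end{remark}

\section{Families and the quadratic twist}

\emph{In this section all schemes are Noetherian and of characteristic zero.}

By the Lefschetz principle, Theorem \ref{main} holds over every
algebraically closed field of characteristic zero. Call a vector bundle on a
principally polarized abelian scheme \emph{minimal} if it is minimal on each
geometric fibre. The Jacobian of a smooth curve with a section carries such
bundles, namely its Picard bundles. The next result is the converse. The
base need not be reduced, and hyperelliptic fibres are allowed.

\begin{theorem}\label{families}
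Suppose that $(A,\lambda)\to S$ is a principally polarized abelian scheme of
relative dimension $g\ge2$ and that $E$ is a minimal bundle on $A$. Let
$C_E$ be the closed subscheme of the dual abelian scheme $\widehat A$ that
is defined by the annihilator of $R^{g-1}\Phi(E)$.

\textup{(i)} $C_E\to S$ is a smooth proper curve of genus $g$, and its
formation commutes with base change.

\textup{(ii)} Restriction of line bundles,
$A=\Pic^0_{\widehat A/S}\to\Pic^0_{C_E/S}$, is an isomorphism of
principally polarized abelian schemes.
\end{theorem}

\begin{proof}
On each geometric fibre $\Phi(E_s)$ is concentrated in degree $g-1$. So
$N'=R^{g-1}\Phi(E)$ is flat over $S$ and commutes with base change
\cite[Theorem 1.6]{M2}. By Theorem \ref{main}, each $N'_s$ is a line bundle
on an Abel--Jacobi curve in $\widehat A_s$. So $N'$ is locally generated by
one element, by Nakayama's lemma, and is therefore a line bundle on $C_E$.
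Hence $C_E$ is flat over $S$, commutes with base change and has the
Abel--Jacobi curves as its geometric fibres. This proves (i).

The homomorphism in (ii) is an isomorphism of ppav's on every geometric
fibre. So it is an isomorphism of abelian schemes, and it respects the
polarizations by rigidity.
\end{proof}

Now suppose that $(A,\lambda)$ is a ppav over a field $k$ that becomes a
Jacobian over $\bark$. According to Serre \cite{LS}, there are a curve $C$
over $k$, a character $\epsilon:\Gal(\bark/k)\to\{\pm1\}$ and an
isomorphism $\iota:JC\otimes\bark\to A\otimes\bark$ of ppav's such that
$\sigma\circ\iota=\epsilon(\sigma)\,\iota\circ\sigma$ on $\bark$-points, for
all $\sigma$. If $C$ is hyperelliptic then $\epsilon$ can be taken to be
trivial. Otherwise $\epsilon$ is unique, and is trivial exactly when
$(A,\lambda)$ is a Jacobian over $k$.

Let $\sE_r$ be the set of isomorphism classes of minimal bundles of rank $r$
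on $A\otimes\bark$. The group $G=(A\times\widehat A)(\bark)$ acts on $\sE_r$
by translation and tensor product, and $\Gal(\bark/k)$ permutes the orbits.

\begin{theorem}\label{twist}
\textup{(i)} $\sE_r$ is empty if $r<g$.

\textup{(ii)} If $r\ge g$, then $G$ acts freely on $\sE_r$. There is one
orbit if $C$ is hyperelliptic. Otherwise there are two, and $[-1_A]$
exchanges them.

\textup{(iii)} If $r\ge g$ and $C$ is not hyperelliptic, then
$\Gal(\bark/k)$ acts on the two orbits through $\epsilon$.
\end{theorem}

\begin{proof}
Part (i) is contained in Theorem \ref{main}. For $r\ge g$ that theorem shows
that $E\mapsto(C_E,R^{g-1}\Phi(E))$ is a bijection from $\sE_r$ to the set of
pairs consisting of a smooth curve of class $\theta_{g-1}$ in
$\widehat A\cong A$ and a line bundle of degree $g-1-r$ on it. Tensoring $E$
by an element of $\Pic^0_A$ translates the pair. Translating $E$ fixes the
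curve and acts simply transitively on its line bundles of the given degree.
No non-zero translation preserves an Abel--Jacobi curve, since it would
preserve a theta divisor. So the action of $G$ is free, and its orbits
correspond to the translation classes of such curves.

By the precise form of Torelli's theorem \cite{LS}, each of these curves is
a translate of $\iota(C)$ or of $-\iota(C)$, where $C$ is embedded in $JC$
by any Abel--Jacobi map over $\bark$. The two classes coincide if and only
if some automorphism of $C$ acts on $JC$ as $-1$, that is, if and only if
$C$ is hyperelliptic. This proves (ii).

Finally, $C_{E^\sigma}=\sigma(C_E)$ for $\sigma\in\Gal(\bark/k)$. Since $C$ is
defined over $k$, its translation class in $JC$ is Galois invariant. So
$\sigma(\iota(C))$ is a translate of $\epsilon(\sigma)\iota(C)$, which
proves (iii).
\end{proof}

\begin{corollary}
A ppav of dimension $g\ge2$ over a field $k$ of characteristic zero is the
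Jacobian of a smooth curve over $k$ if and only if there is a minimal bundle
$E$ on $A\otimes\bark$ each of whose Galois conjugates is a translate of $E$
tensored with an element of $\Pic^0_A$.
\end{corollary}

\begin{proof}
Combine Theorems \ref{main} and \ref{twist}.
\end{proof}

\end{document}
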